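\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}

\begin{document}
\title{Truncation of Generalized Functions of Bounded Deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A truncation theorem for Dal Maso's space $GBD$ is established in every dimension. On a bounded domain whose boundary has finite area, each $GBD$ function agrees with a $BD$ function outside a set of arbitrarily small perimeter and volume. The perimeter is controlled by the area of the large jumps. The theorem of Cagnetti, Chambolle and Scardia for strains in $L^p$, $p>1$, is thereby extended to $p=1$ and to strains that are measures. The proof uses splines on randomly shifted lattices whose edge directions generate a basis of the symmetric matrices. A Korn--Poincar\'e inequality with perimeter control, approximate differentiability almost everywhere, and the rank-one structure of the Cantor part follow for all $GBD$ functions.
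\end{abstract}
\maketitle

\section{Introduction}
Displacements whose symmetric gradient is a finite measure form the space $BD$, which is the natural setting of linearized plasticity~\cite{Temam,ACD}. In fracture mechanics the energy bounds the area of a crack but not its opening, and $BD$ is too small. Dal Maso~\cite{DalMaso} therefore introduced the space $GBD$ of generalized functions of bounded deformation. It is defined through one-dimensional slices, on which every jump larger than one is counted as one.

The scalar counterpart of this space is handled by truncation. The function $\max\{-M,\min\{f,M\}\}$ has bounded variation and equals $f$ outside the set $\{|f|>M\}$, whose perimeter is controlled by the coarea formula. Fine properties thus pass from $BV$ to the larger space. Nothing similar is immediate for displacements, since the symmetric gradient of a truncated field involves the full gradient, which is not controlled in $L^1$~\cite{Ornstein}.

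Substitutes have been found for displacements with a small jump set. Chambolle, Conti and Francfort~\cite{CCF} proved a Korn--Poincar\'e inequality outside an exceptional set of small volume, and Chambolle and Crismale~\cite{CCcompact} gave a version in $GBD$. The perimeter of that set is not controlled. Perimeter bounds were obtained in the plane by Conti, Focardi and Iurlano~\cite{CFI} and by Friedrich~\cite{Friedrich}. Cagnetti, Chambolle and Scardia~\cite{CCS} then proved in every dimension that a function in $GSBD^p$, $p>1$, with a small jump set agrees with a $W^{1,p}$ function outside a set of small perimeter. They deduced that $GSBD^p$ functions have an approximate gradient. These perimeter bounds require a strain in $L^p$ with $p>1$ and no Cantor part. To our knowledge, both the perimeter bound and the existence of the approximate gradient have remained open in $GBD$, where~\cite{DalMaso} provides only the approximate symmetric gradient.

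We shall settle both questions. Let $\Omega\subset\R^n$ be bounded and open with $\Hn(\partial\Omega)<\infty$. Extend $u\in GBD(\Omega)$ by zero, and let $J^M$ be the set where the extension jumps by at least $M\ge1$. Theorem~\ref{thm:GBD} gives $v_M\in BD(\Omega)$ and a set $\omega_M$ such that
\begin{equation}\label{intro:main}
u=v_M\ \text{ a.e. in }\Omega\setminus\omega_M,\qquad
\Per(\omega_M)\le C\,\Hn(J^M),\qquad
|Ev_M|(\Omega)\le CM\big(\hat\mu_u(\Omega)+\Hn(\partial\Omega)\big).
\end{equation}
Here $C$ depends only on $n$, and $\hat\mu_u$ is the measure in the definition of $GBD$. No smallness is assumed, and $\Hn(J^M)\to0$ as $M\to\infty$. We derive \eqref{intro:main} from Theorem~\ref{thm:main}, which allows any crack of finite area, involves only $n(n+1)/2$ slicing directions, and increases the strain energy by at most a factor $1+\varepsilon$.

The overall scheme is taken from earlier work. We discretize on a randomly shifted lattice as in Chambolle~\cite{Chambolle}. We clear a ball of cracks with a Whitney covering near a well chosen sphere as in Chambolle, Conti and Iurlano~\cite{CCI}, and we iterate over coverings as in~\cite{CCS}. The number of iterations is unbounded, so each of them may increase the energy only by a factor close to one. For $p>1$ this factor comes from comparing mollified strains, as in~\cite{CCF,CCI}. For $p=1$ the strain can concentrate on the exceptional set, and we use a one-sided estimate instead. We measure the strain by
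\[
\sum_{\xi\in\Xi}|\xi\cdot e(w)\xi|,\qquad \Xi=\{e_i\}_{i}\cup\{e_i+e_j\}_{i<j},
\]
and replace $w$ by a spline on a coarse lattice whose edges miss the cracks. Each term of this energy is then bounded, with constant one, by the tangential differences of $w$ along lattice edges.

The argument relies on slicing. It does not apply to operators without a slicing formula, such as the traceless symmetric gradient.

Section~\ref{sec:pre} fixes notation and recalls the known results that we use. Section~\ref{sec:local} introduces the local approximations by splines and by rigid motions. In Section~\ref{sec:holes} we remove finitely many holes from the domain of a $C^1$ displacement. The main estimate is proved in Section~\ref{sec:main} and applied to $GBD$ in Section~\ref{sec:GBD}.

\section{Notation and background}\label{sec:pre}
The following conventions hold throughout.
\begin{itemize}
\item The dimension is $n\ge2$, and the positive constants $c$, $C$ depend only on $n$.
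\item $B(x,r)$ is an open ball and $B_r=B(0,r)$.
\item $U_t=\{x\in U:\dist(x,\R^n\setminus U)>t\}$ for an open set $U$. In particular $(\R^n)_t=\R^n$.
\item $a\odot b=(a\otimes b+b\otimes a)/2$ and $e(w)=(\nabla w+\nabla w^{\intercal})/2$.
\item A rigid motion is an affine map $a$ with $e(a)=0$.
\item $\Per$ is the perimeter in $\R^n$.
\end{itemize}

\subsection{Edge bases and the strain energy}
Let $z_0,\ldots,z_n$ be the vertices of a simplex and $t_{ij}=z_j-z_i$. The tensors $t_{ij}\otimes t_{ij}$, $i<j$, form a basis of the symmetric matrices; see, e.g., \cite[Section 5]{ChenHuang}. Indeed, for a symmetric matrix $A$,
\begin{equation}\label{eq:polar}
2\,t_{0i}\cdot At_{0j}=t_{0i}\cdot At_{0i}+t_{0j}\cdot At_{0j}-t_{ij}\cdot At_{ij}.
\end{equation}
Polarization also shows that $\|A\|:=\sum_{\xi\in\Xi}|\xi\cdot A\xi|$ is a norm on symmetric matrices. For a $C^1$ field $w$ we set
\[
\Phi(w;W):=\int_W\|e(w)\|\dd x .
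\]

We also use an elementary fact. If $a$ is affine, $B$ is a ball and $F\subset B$ satisfies $|F|\ge|B|/4$, then
\begin{equation}\label{eq:affine}
\sup_B|a|\le \frac{C}{|B|}\int_F|a|\dd x .
\end{equation}

\subsection{Slices}
For $\xi\ne0$, $y\in\xi^\perp$, a set $A$ and a field $u$, write
\[
A^\xi_y=\{t\in\R:y+t\xi\in A\},\qquad u^\xi_y(t)=u(y+t\xi)\cdot\xi .
\]
Integrals in $y$ are taken with respect to $\Hn$ on $\xi^\perp$. A Borel set $\Gamma$ satisfies $\int\#\Gamma^\xi_y\dd y\le\Hn(\Gamma)$. Let $\Omega$ be open, $u:\Omega\to\R^n$ measurable, and $\Hn(\Gamma)<\infty$. Then $(\Omega\setminus\Gamma)^\xi_y$ is open for a.e.\ $y$, and we define
\begin{equation}\label{eq:Phi}
\Phi(u;\Omega\setminus\Gamma):=\sum_{\xi\in\Xi}|\xi|\int_{\xi^\perp}|Du^\xi_y|\big((\Omega\setminus\Gamma)^\xi_y\big)\dd y .
\end{equation}
The integrand is $+\infty$ if the slice is not in $BV_{\rm loc}((\Omega\setminus\Gamma)^\xi_y)$, and the integral may be read as an upper integral. For $C^1$ fields this agrees with the previous definition.

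\subsection{Functions of bounded deformation}
A field $v\in L^1(\Omega;\R^n)$ belongs to $BD(\Omega)$ if its distributional symmetric gradient $Ev$ is a finite measure. We need the following facts, in which $B$ is a ball.
\begin{itemize}
\item[(B1)] For $v\in BD(B)$ there is a rigid motion $a$ with $\|v-a\|_{L^{n/(n-1)}(B)}\le C|Ev|(B)$. Bounded subsets of $BD(B)$ are precompact in $L^1(B)$ \cite{Temam}.
\item[(B2)] Such a $v$ is approximately differentiable a.e., and $|\{|\nabla v-\nabla a|>t\}|\le C|Ev|(B)/t$ for $t>0$ \cite{ACD}.
\item[(B3)] For a unit vector $\zeta$ and a Borel set $A$, one has $\zeta\cdot Ev(A)\zeta=\int Dv^\zeta_y(A^\zeta_y)\dd y$. The same identity holds for the Cantor parts $E^cv$ and $D^cv^\zeta_y$, and for the total variations of these measures \cite{ACD}.
\item[(B4)] The polar ${\rm d}E^cv/{\rm d}|E^cv|$ has the form $a(x)\odot b(x)$ for $|E^cv|$-a.e.\ $x$ \cite{DPR}.
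\end{itemize}
By (B3), $\Phi(v;\Omega)=\sum_{\xi\in\Xi}|\xi\cdot Ev\,\xi|(\Omega)$. This is comparable to $|Ev|(\Omega)$ and lower semicontinuous under $L^1_{\rm loc}$ convergence.

\subsection{Generalized functions of bounded deformation}
Let $\Omega$ be bounded and open. For a function $f$ of one variable, $J^1_f$ is the set of its jumps of size at least one. Following \cite{DalMaso}, a measurable $u:\Omega\to\R^n$ belongs to $GBD(\Omega)$ if there is a finite Borel measure $\lambda$ with the following property. For each unit vector $\zeta$, almost every slice $u^\zeta_y$ lies in $BV_{\rm loc}(\Omega^\zeta_y)$, and for each Borel set $A\subset\Omega$
\begin{equation}\label{eq:GBD}
\int_{\zeta^\perp}\Big(|Du^\zeta_y|\big(A^\zeta_y\setminus J^1_{u^\zeta_y}\big)+\#\big(A^\zeta_y\cap J^1_{u^\zeta_y}\big)\Big)\dd y\le\lambda(A).
\end{equation}
The least such $\lambda$ is denoted by $\hat\mu_u$.

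We use two results of \cite{DalMaso}. First, the jump set $J_u$ is a countably $(\Hn,n-1)$-rectifiable Borel set, with normal $\nu_u$ and jump $[u]\in\R^n$. Second, for every $\zeta$ and a.e.\ $y$, the slice $u^\zeta_y$ jumps exactly at those points of $(J_u)^\zeta_y$ where $[u]\cdot\zeta\ne0$, and the size of the jump is $|[u]\cdot\zeta|$. We put
\[
J_u^M:=\{x\in J_u:|[u](x)|\ge M\}.
\]

\section{Local Approximation by Splines and Rigid Motions}\label{sec:local}
This section provides two ways of replacing a displacement locally. Splines preserve the energy with constant one and are used in the interior of a ball. Rigid motions lose a constant factor and are used only in a thin shell.

\subsection{Splines on a shifted lattice}
Let $\delta>0$ and $\Lambda=z+\delta\Z^n$. An \emph{edge} is a segment $[k,k+\delta\xi]$ with $k\in\Lambda$ and $\xi\in\Xi$. Given values $w(k)$, let $\bar w$ equal $w(k)$ on the cell $k+\delta[-\frac12,\frac12)^n$. Let $\nu_\xi$ be the uniform probability measure on the segment $[-\delta\xi/2,\delta\xi/2]$. Let $\nu$ be the convolution of all $\nu_\xi$, $\xi\in\Xi$, and of a smooth, even probability density supported in $B_\delta$. Define
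\[
Sw:=\nu*\bar w,\qquad b:=1+\sqrt n+\sum_{\xi\in\Xi}|\xi| .
\]
Thus $Sw$ is a mollified box spline series~\cite{BHR}.

\begin{example}
For $n=2$ the set $\Xi=\{e_1,e_2,e_1+e_2\}$ generates the three-direction mesh. The convolution of the three measures $\nu_\xi$ is a multiple of its piecewise linear hat function.
\end{example}

\begin{lemma}\label{lem:spline}
The operator $S$ has the following properties.
\begin{itemize}
\item[(a)] $Sw=\sum_k\alpha_kw(k)$, where $\alpha_k\in C_c^\infty(B(k,b\delta))$, $\alpha_k\ge0$, $\sum_k\alpha_k=1$ and $\int\alpha_k=\delta^n$.
\item[(b)] $Sa=a$ for every affine $a$.
\item[(c)] For every measurable set $W$,
\begin{equation}\label{eq:spline}
\Phi(Sw;W)\le\delta^{n-1}\sum\big|(w(k+\delta\xi)-w(k))\cdot\xi\big| .
\end{equation}
The sum runs over the edges that are contained in $B(x,b\delta)$ for some $x\in W$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), take $\alpha_k$ to be the convolution of $\nu$ with the indicator function of the cell of $k$.

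The difference $\bar a-a$ is a sum of $n$ functions. The $i$-th one depends only on $x_i$, is $\delta$-periodic and has mean zero, so convolution with $\nu_{e_i}$ annihilates it. As $\nu$ is even, $\nu*a=a$. This proves (b).

For (c), write $\nu=\nu'*\nu_\xi$. Then
\[
\xi\cdot e(Sw)\xi=\partial_\xi(Sw\cdot\xi)=\delta^{-1}\nu'*\big[\big(\bar w(\cdot+\delta\xi/2)-\bar w(\cdot-\delta\xi/2)\big)\cdot\xi\big].
\]
The bracket equals $(w(k+\delta\xi)-w(k))\cdot\xi$ on the cube of side $\delta$ centered at $k+\delta\xi/2$. The convolution of the indicator function of this cube with $\nu'$ is nonnegative and has integral $\delta^n$. It vanishes at $x$ unless the edge lies in $B(x,b\delta)$. Integrate over $W$ and sum over $\xi$.
\end{proof}

We will choose the shift $z$ uniformly at random in $[0,\delta)^n$. For measurable $f\ge0$, the expectation satisfies
\begin{equation}\label{eq:mean}
\mathbb E\sum_{k\in\Lambda}f(k)=\delta^{-n}\int_{\R^n}f\dd x .
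\end{equation}

\subsection{Rigid motions in a perforated ball}
For a finite set $X\subset\R^n$, let $K_X$ be the union of the closed unit balls centered at the points of $X$. These balls are called \emph{holes}. The next lemma is a simple case of the inequality in \cite{CCF}, and we include a proof.

\begin{lemma}\label{lem:rigid}
There is $\theta_0=\theta_0(n)>0$ with the following property. Let $B$ be a ball of radius $\rho\ge1$ that meets $m\le\theta_0\rho^{n-1}$ holes, and let $w\in C^1(B\setminus K_X;\R^n)$. Then there are a rigid motion $a$ and a measurable set $G\subset B\setminus K_X$ such that
\[
|B\setminus G|\le C\rho m,\qquad \int_G|w-a|\dd x\le C\rho\,\Phi(w;B\setminus K_X).
\]
If $m=0$, then $G=B$.
\end{lemma}
\begin{proof}
Put $E=\Phi(w;B\setminus K_X)$, which we may assume finite. For $x,y\in B$ define
\[
V=\{(x,y):[x,y]\cap K_X\ne\varnothing\},\qquad g(x,y)=\int_{[x,y]\setminus K_X}|e(w)|\dd\mathcal H^1 .
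\]
Integrating in $x$ for fixed $y-x$ gives $|V|\le C\rho^{n+1}m$ and $\iint g\le C\rho^{n+1}E$. Moreover,
\begin{equation}\label{eq:bar}
|(w(x)-w(y))\cdot(x-y)|\le|x-y|\,g(x,y)\quad\text{for }(x,y)\notin V .
\end{equation}

Choose $z_0,\ldots,z_n$ independently and uniformly in balls of radius $c\rho$ around the vertices of a regular simplex inscribed in the ball concentric with $B$ of radius $\rho/2$. For small $c$ they span a shape regular simplex. Some pair $(z_i,z_j)$, $i<j$, lies in $V$ with probability at most $C\theta_0$, which is less than $1/4$ for small $\theta_0$. By Markov's inequality we can fix the points so that no such pair lies in $V$ and
\[
\sum_{i<j}g(z_i,z_j)\le C\rho^{1-n}E,\qquad
\sum_i\int_Bg(x,z_i)\dd x\le C\rho E,\qquad |B\setminus G|\le C\rho m,
\]
where $G=\{x\in B:(x,z_i)\notin V\text{ for all }i\}$.

Let $\ell$ be the affine interpolant of $w$ at these points. By \eqref{eq:polar} and \eqref{eq:bar}, $|e(\ell)|\le C\rho^{-n}E$. The rigid motion $a(x)=\ell(x)-e(\ell)(x-z_0)$ therefore satisfies $|w(z_i)-a(z_i)|\le C\rho^{1-n}E$. For $x\in G$, \eqref{eq:bar} and the identity $(a(x)-a(z_i))\cdot(x-z_i)=0$ give
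\[
|(w(x)-a(x))\cdot(x-z_i)|\le C\rho\big(g(x,z_i)+\rho^{1-n}E\big).
\]
The differences of the vectors $x-z_i$ are the edges of the simplex. Hence $|w(x)-a(x)|\le C\sum_ig(x,z_i)+C\rho^{1-n}E$, and integration over $G$ finishes the proof.
\end{proof}

\section{Removal of Holes}\label{sec:holes}
A \emph{configuration} on an open set $U$ is a pair $(X,w)$, where $X\subset\R^n$ is finite, $w\in C^1(U\setminus K_X;\R^n)$, and $\Phi(w;U\setminus K_X)<\infty$. In this section we modify a configuration until no hole is left. We first work in one ball and then iterate.

\subsection{One ball}
\begin{lemma}\label{lem:step}
There is $\theta_*=\theta_*(n)>0$ with the following property. Let $0<\theta\le\theta_*$, and let $(X,w)$ be a configuration on $U\supset B_{2r}$ with
\[
1\le m:=\#(X\cap B_{2r})\le\theta r^{n-1}.
\]
Then there is a configuration $(X',w')$ on $U$ such that
\begin{itemize}
\item[(i)] outside $B_{7r/4}$ we have $X'=X$, $K_{X'}=K_X$ and $w'=w$;
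\item[(ii)] $X'\cap B_r=\varnothing$ and $\#(X'\setminus X)\le C\theta^{1/n}m$;
\item[(iii)] $\Phi(w';B_{2r}\setminus K_{X'})\le(1+C\theta^{1/n})\,\Phi(w;B_{2r}\setminus K_X)$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $K=K_X$ and $\Phi_0=\Phi(w;B_{2r}\setminus K)$. Set
\[
\eta=\theta^{1/n},\qquad\delta=\eta r,\qquad\kappa=2b+2,\qquad L=100\kappa .
\]
Then $1\le m\le\eta\delta^{n-1}$. Taking $\theta_*$ small, we may assume $\delta\ge4$ and $3L\delta\le r/8$.

\step{1} \emph{Choice of a shell.} Averaging over $R\in(5r/4,3r/2)$, we find $R$ such that the shell $\Sigma=\{x:||x|-R|<3L\delta\}$ satisfies
\begin{equation}\label{eq:shell}
\#(X\cap\Sigma)\le C\eta m,\qquad\Phi(w;\Sigma\setminus K)\le C\eta\Phi_0 .
\end{equation}
Note that $\Sigma\subset B_{13r/8}\setminus B_{9r/8}$.

\step{2} \emph{A Whitney covering.} Let
\[
T=\{R-2L\delta\le|x|\le R\},\qquad\rho(x)=\min\big\{\delta,\max\{1,(R-|x|)/L\}\big\}.
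\]
The function $\rho$ is $1/L$-Lipschitz. Choose a maximal family of points $x_j\in T$ for which the balls $B(x_j,\rho_j/5)$ are disjoint, where $\rho_j=\rho(x_j)$. The balls $B(x_j,\rho_j/2)$ then cover $T$. Put
\[
W_j=B(x_j,\rho_j),\qquad W_j^*=B(x_j,\kappa\rho_j),\qquad W_j^{**}=B(x_j,2\kappa\rho_j).
\]
On $W_j^{**}$ we have $|\rho-\rho_j|\le\rho_j/50$. The balls $W_j^{**}$ thus have bounded overlap, and they lie in $\Sigma$. If $W_j\cap W_l\ne\varnothing$, then $\rho_l\le2\rho_j$ and $W_j\subset W_l^*$. Take nonnegative $\phi_j\in C_c^\infty(W_j)$ with $|\nabla\phi_j|\le C/\rho_j$ and $\sum_j\phi_j=1$ near $T$.

The ball $W_j^*$ meets at most $m_j:=\#(X\cap W_j^{**})$ holes. Call $j$ \emph{good} if $m_j\le\theta_1\rho_j^{n-1}$, and \emph{bad} otherwise. Here $\theta_1=\theta_1(n)<2^{1-n}$ is so small that Lemma~\ref{lem:rigid} applies in $W_j^*$ for good $j$ and gives $a_j$ and $G_j$ with
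\begin{equation}\label{eq:aj}
|W_j^*\setminus G_j|\le C\rho_jm_j\le2^{-n-2}|W_j|,\qquad
\int_{G_j}|w-a_j|\dd x\le C\rho_jE_j ,
\end{equation}
where $E_j=\Phi(w;W_j^*\setminus K)$. Bounded overlap and \eqref{eq:shell} imply
\begin{equation}\label{eq:sums}
\sum_jE_j\le C\eta\Phi_0,\qquad\sum_jm_j\le C\eta m,\qquad\sum_{j\text{ bad}}\rho_j^{n-1}\le C\eta m .
\end{equation}
If $j$ and $l$ are good and $W_j\cap W_l\ne\varnothing$, then $G_j\cap G_l$ fills at least half of $W_j$. By \eqref{eq:affine} and \eqref{eq:aj},
\begin{equation}\label{eq:neighbors}
\int_{W_j}|a_j-a_l|\dd x\le C\rho_j(E_j+E_l).
\end{equation}

\step{3} \emph{Choice of a lattice.} Call a good index $j$ \emph{inner} if $\rho_j\ge\delta/2$. For a random lattice $\Lambda$ of spacing $\delta$, let $\mathcal A$ be the event that no edge meets $K\cap B_{R-L}$ and that $\Lambda\cap W_j^*\subset G_j$ for all inner $j$. By \eqref{eq:mean}, \eqref{eq:aj} and \eqref{eq:sums}, the probability that $\mathcal A$ fails is at most $Cm\delta^{1-n}\le C\eta$.

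Let $f_\xi=|\xi\cdot e(w)\xi|$ on $B_{R-L}\setminus K$ and $f_\xi=0$ elsewhere. Define
\[
F=\delta^{n-1}\sum_{\xi\in\Xi}\sum_{k\in\Lambda}\int_0^\delta f_\xi(k+t\xi)\dd t,\qquad
H=\delta^{n-1}\sum_{j\text{ inner}}\ \sum_{k\in\Lambda\cap G_j}|w(k)-a_j(k)| .
\]
The same three formulas give $\mathbb EF=\Phi(w;B_{R-L}\setminus K)$ and $\mathbb EH\le C\eta\Phi_0$. Let $C_1=C_1(n)$ be the constant in \eqref{eq:inner} below, which does not depend on $\Lambda$. We can fix a lattice in $\mathcal A$ for which
\begin{equation}\label{eq:FH}
F+C_1H\le\frac{\mathbb E(F+C_1H)}{1-C\eta}\le\Phi(w;B_{R-L}\setminus K)+C\eta\Phi_0 .
\end{equation}
The spline $s=Sw$ is smooth near the closure of $B_{R-L\delta}$, where it involves only edges contained in $B_{R-L}$. These edges miss $K$, so \eqref{eq:spline} yields
\begin{equation}\label{eq:s}
\Phi(s;B_{R-L\delta})\le F .
\end{equation}

\step{4} \emph{The new configuration.} Let $D$ be the union of the bad balls $W_j$. Cover their boundary spheres by unit balls with centers on these spheres, and let $Y$ be the set of centers. Since $\rho_j\ge1$, \eqref{eq:sums} allows us to take $\#Y\le C\eta m$. Put
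\[
X'=\{x\in X:|x|\ge R-L-1\}\cup Y .
\]
Then (ii) holds. Also $K_{X'}$ contains $\partial D$ and $K\setminus B_{R-L}$.

Choose smooth radial cutoffs $\chi_{\rm in}$ and $\chi_{\rm out}$ with values in $[0,1]$ as follows. The first equals $1$ for $|x|\le R-2L\delta$ and $0$ for $|x|\ge R-L\delta$, with $|\nabla\chi_{\rm in}|\le C/\delta$. The second equals $0$ for $|x|\le R-L$ and $1$ for $|x|\ge R$, with $|\nabla\chi_{\rm out}|\le C$. Set $\chi=1-\chi_{\rm in}-\chi_{\rm out}$ and $p=\sum_{j\text{ good}}\phi_ja_j$. On $U\setminus K_{X'}$ define
\[
w'=0\ \text{ in }D,\qquad w'=\chi_{\rm in}s+\chi p+\chi_{\rm out}w\ \text{ outside }D .
\]
This field is $C^1$, and (i) holds.

\step{5} \emph{The energy.} Outside $\overline D\cup K_{X'}$ we have
\begin{equation}\label{eq:strain}
e(w')=\chi_{\rm in}e(s)+\chi_{\rm out}e(w)+\chi e(p)+\nabla\chi_{\rm in}\odot(s-p)+\nabla\chi_{\rm out}\odot(w-p).
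\end{equation}
The last three terms vanish outside $T$. On $T'=T\setminus(\overline D\cup K_{X'})$ the good $\phi_j$ sum to one.

On $T'\cap W_j$ with $j$ good, $e(p)=\sum_{l\text{ good}}\nabla\phi_l\odot(a_l-a_j)$. These sets cover $T'$, so \eqref{eq:neighbors} and \eqref{eq:sums} give
\[
\int_{T'}\|e(p)\|\dd x\le C\eta\Phi_0 .
\]

Suppose that a good ball $W_j$ meets $\supp\nabla\chi_{\rm out}$, where $\rho=1$. Then $\rho_j\le2$ and $m_j\le2^{n-1}\theta_1<1$. Thus $m_j=0$ and $G_j=W_j^*$. Since $w-p=\sum\phi_j(w-a_j)$ on $T'$, we obtain
\[
\int_{T'}\|\nabla\chi_{\rm out}\odot(w-p)\|\dd x\le C\sum_jE_j\le C\eta\Phi_0 .
\]

Suppose next that a good ball $W_j$ meets $\supp\nabla\chi_{\rm in}$, where $\rho=\delta$. Then $j$ is inner. Every lattice point within distance $b\delta$ of $W_j$ lies in $W_j^*$, and hence in $G_j$. By Lemma~\ref{lem:spline}(a) and (b),
\[
\int_{W_j\cap B_{R-L\delta}}|s-a_j|\dd x\le\delta^n\sum_{k\in\Lambda\cap G_j}|w(k)-a_j(k)| .
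\]
Since $s-p=\sum\phi_j(s-a_j)$ on $T'\cap B_{R-L\delta}$, it follows that
\begin{equation}\label{eq:inner}
\int_{T'}\|\nabla\chi_{\rm in}\odot(s-p)\|\dd x\le C_1H .
\end{equation}

Inserting these three bounds and \eqref{eq:s} into \eqref{eq:strain}, we get
\[
\Phi(w';B_{2r}\setminus K_{X'})\le F+C_1H+\Phi\big(w;B_{2r}\setminus(B_{R-L}\cup K)\big)+C\eta\Phi_0 .
\]
Together with \eqref{eq:FH} this is (iii).
\end{proof}

\subsection{Iteration over coverings}
The number of holes is an integer, so a geometric decay removes all of them in finitely many rounds.

\begin{proposition}\label{prop:fill}
Let $0<\theta\le c$, let $(X,w)$ be a configuration on $U$, and put $N=\#X$. There are a number $t\le C(N/\theta)^{1/(n-1)}$, a field $v\in C^1(U_t;\R^n)$, and a finite union $\omega\supset K_X$ of balls with radii $R_i$ such that
\[
v=w\ \text{ on }U_t\setminus\omega,\qquad\sum_iR_i^{n-1}\le\frac{CN}\theta,\qquad
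\Phi(v;U_t)\le(1+C\theta^{1/n})\,\Phi(w;U\setminus K_X).
\]
\end{proposition}
\begin{proof}
We describe one round with parameter $\theta$, assuming $N\ge1$. For $x\in X$, let $r_x/2$ be the largest $\tau\in2^{\Z}$ with $\#(X\cap B(x,2\tau))>\theta\tau^{n-1}$. It exists because the inequality holds for small $\tau$ and fails for large $\tau$. With $N_x=\#(X\cap B(x,r_x))$, maximality gives
\begin{equation}\label{eq:stop}
\begin{gathered}
r_x^{n-1}\le2^{n-1}N_x/\theta,\qquad
\#(X\cap B(x,2r_x))\le\theta r_x^{n-1}\le2^{n-1}N_x,\\
\#(X\cap B(x,8r_x))\le\theta(4r_x)^{n-1}\le8^{n-1}N_x .
\end{gathered}
\end{equation}
In particular $r_x\ge1$. Vitali's lemma for finite families provides $I\subset X$ such that the balls $B(x,2r_x)$, $x\in I$, are disjoint and the balls $B(x,6r_x)$ cover $X$. Therefore
\begin{equation}\label{eq:cover}
8^{1-n}N\le\sum_{x\in I}N_x\le N,\qquad\sum_{x\in I}r_x^{n-1}\le2^{n-1}N/\theta .
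\end{equation}

Let $t_0=4\max_{x\in I}r_x$, and treat each $x\in I$ separately. If $B(x,2r_x)\subset U$, apply Lemma~\ref{lem:step} in this ball. It removes at least $N_x$ points and adds at most $C\theta^{1/n}2^{n-1}N_x\le N_x/2$ points. If $B(x,2r_x)\not\subset U$, this ball is disjoint from $U_{t_0}$. We then delete the $N_x$ points of $X\cap B(x,r_x)$, whose holes do not meet $U_{t_0}$.

The balls are disjoint, so these operations do not interfere. They produce a configuration on $U_{t_0}$ with at most $qN$ holes, where $q=1-\frac128^{1-n}$. The energy grows at most by the factor $1+C\theta^{1/n}$. The field is unchanged outside the selected balls, and these balls contain every deleted hole.

Now repeat the round with the parameters $\theta_k=q^{k/2}\theta$, $k=0,1,\ldots$. Round $k$ starts with $N_k\le q^kN$ holes, so the process stops with no holes and a $C^1$ field $v$. Let $\omega$ be the union of the balls $B(x,2r_x)$ selected in all rounds. Since $N_k/\theta_k\le q^{k/2}N/\theta$, the bounds on $\sum R_i^{n-1}$ and on $t$ follow from \eqref{eq:cover} by summing geometric series. Finally, $\prod_k(1+C\theta_k^{1/n})\le1+C\theta^{1/n}$ after enlarging $C$.
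\end{proof}

\section{Removal of Cracks}\label{sec:main}
We now pass from finitely many holes to an arbitrary crack of finite area. The operator $S$ is used a second time, on a fine lattice.

\begin{theorem}[Removal of cracks]\label{thm:main}
Let $\Omega\subset\R^n$ be open, $u:\Omega\to\R^n$ measurable, and $\Gamma\subset\Omega$ a Borel set with $\Hn(\Gamma)<\infty$ and $\Phi(u;\Omega\setminus\Gamma)<\infty$. Let $0<\varepsilon\le1$, and let $d>0$ satisfy
\begin{equation}\label{eq:d}
\Hn(\Gamma)\le c\,\varepsilon^{n+1}d^{n-1}.
\end{equation}
Then there are $v\in BD_{\rm loc}(\Omega_d)$ and a set $\omega\subset\R^n$ of finite volume such that $v=u$ a.e.\ in $\Omega_d\setminus\omega$ and
\begin{align}
\Per(\omega)+|\omega|^{(n-1)/n}&\le C\varepsilon^{-n-1}\Hn(\Gamma),\label{eq:per}\\
\Phi(v;\Omega_d)&\le(1+\varepsilon)\,\Phi(u;\Omega\setminus\Gamma).\label{eq:energy}
\end{align}
\end{theorem}
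\begin{proof}
Write $\Phi_0=\Phi(u;\Omega\setminus\Gamma)$ and fix a Borel representative of $u$.

\step{1} \emph{Discretization.} Take a random lattice $\Lambda$ of spacing $h$, and let $w_h=Su$ on $\Omega_{bh}$. An edge contained in $\Omega$ is \emph{broken} if it meets $\Gamma$, and \emph{intact} otherwise. Let $X_h$ be the set of initial points of the broken edges, and put
\[
F_h=h^{n-1}\sum_{\text{intact edges}}\big|(u(k+h\xi)-u(k))\cdot\xi\big|,\qquad
I_h=\int_{\Omega_{bh}}\exp(-|x|)\min\{1,|w_h-u|\}\dd x .
\]

The set $\Gamma-[0,h\xi]$ is analytic, hence Lebesgue measurable. By slicing, its volume is at most $h|\xi|\Hn(\Gamma)$. On any interval, $\int|f(t+h)-f(t)|\dd t\le h|Df|$, where the integral is over those $t$ for which $[t,t+h]$ lies in the interval. Hence \eqref{eq:mean} and \eqref{eq:Phi} give
\[
\mathbb E\,\#X_h\le Ch^{1-n}\Hn(\Gamma),\qquad\mathbb EF_h\le\Phi_0 .
\]
By Lemma~\ref{lem:spline}(a) and \eqref{eq:mean},
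\[
\mathbb EI_h\le h^{-n}\int_{B_{bh}}\int_{\Omega_{bh}}\exp(-|x|)\min\{1,|u(x+y)-u(x)|\}\dd x\dd y .
\]
This tends to zero as $h\to0$, because translations are continuous for local convergence in measure.

The event $F_h\le(1+\varepsilon/3)\Phi_0$ has probability at least $\varepsilon/4$. Each of $\#X_h$ and $I_h$ exceeds $12/\varepsilon$ times its mean with probability at most $\varepsilon/12$. For every $h$ we can therefore fix a lattice such that
\begin{equation}\label{eq:choice}
F_h\le(1+\varepsilon/3)\Phi_0,\qquad h^{n-1}\#X_h\le C\varepsilon^{-1}\Hn(\Gamma),\qquad I_h\to0\ \text{ as }h\to0 .
\end{equation}
Let $K_h$ be the union of the closed balls of radius $bh$ centered on $X_h$. For $x\in\Omega_{bh}\setminus K_h$, every edge in $B(x,bh)$ is intact. Thus \eqref{eq:spline} gives $\Phi(w_h;\Omega_{bh}\setminus K_h)\le F_h$.

\step{2} \emph{Removal of the holes.} After a dilation by $(bh)^{-1}$, the pair $(X_h,w_h)$ is a configuration. Apply Proposition~\ref{prop:fill} with $\theta$ a small multiple of $\varepsilon^n$, chosen so that $(1+\varepsilon/3)(1+C\theta^{1/n})\le1+\varepsilon$, and undo the dilation. We obtain a finite union of balls $\omega_h$ whose radii satisfy
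\[
\sum_iR_i^{n-1}\le P:=C\varepsilon^{-n-1}\Hn(\Gamma).
\]
In particular $\Per(\omega_h)+|\omega_h|^{(n-1)/n}\le CP$. The domain shrinks by at most $CP^{1/(n-1)}$. If $c$ in \eqref{eq:d} is small, this is at most $d/4$, and $|\omega_h|\le\frac12|B_{d/4}|$. For small $h$ we thus have $v_h\in C^1(\Omega_{d/2};\R^n)$ with
\[
v_h=w_h\ \text{ on }\Omega_{d/2}\setminus\omega_h,\qquad\Phi(v_h;\Omega_{d/2})\le(1+\varepsilon)\Phi_0 .
\]

\step{3} \emph{Passage to the limit.} Along a sequence $h\to0$, the indicator functions of $\omega_h$ converge in $L^1_{\rm loc}(\R^n)$ to that of a set $\omega$. This set satisfies \eqref{eq:per} by lower semicontinuity.

Let $B=B(x,d/4)$ with $x\in\Omega_d$. By (B1) there are rigid motions $a_h$ such that $v_h-a_h$ is bounded in $BD(B)$. By \eqref{eq:choice}, $w_h\to u$ in measure on $B$. For small $h$, the fields $v_h=w_h$ are therefore uniformly bounded on subsets of $B\setminus\omega_h$ of volume at least $|B|/4$. Then \eqref{eq:affine} shows that $a_h$ is bounded, so $v_h$ is bounded in $BD(B)$.

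By (B1) and a diagonal argument, a subsequence of $v_h$ converges in $L^1_{\rm loc}(\Omega_d)$ to some $v\in BD_{\rm loc}(\Omega_d)$. We have $v=u$ a.e.\ in $\Omega_d\setminus\omega$, and \eqref{eq:energy} follows from the lower semicontinuity of $\Phi$.
\end{proof}

\begin{remark}
For $\Omega=\R^n$ one may take $d$ arbitrarily large, so \eqref{eq:d} is no restriction. The space $BD_{\rm loc}$ in the conclusion cannot be replaced by $BV_{\rm loc}$. Indeed, $\Gamma=\varnothing$ forces $v=u$, and Korn's inequality fails in $L^1$ \cite{Ornstein}.
\end{remark}

\section{Truncation and Fine Properties in $GBD$}\label{sec:GBD}
In this section Theorem~\ref{thm:main} is applied with $\Gamma$ equal to the set of large jumps.

\subsection{Truncation}
\begin{lemma}\label{lem:GBD}
Let $u\in GBD(\Omega)$ and $M\ge1$. Then
\[
\Hn(J_u^M)\le C\hat\mu_u(J_u^M),\qquad\Phi(u;\Omega\setminus J_u^M)\le CM\hat\mu_u(\Omega\setminus J_u^M).
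\]
In particular $\Hn(J_u^M)\to0$ as $M\to\infty$.
\end{lemma}
\begin{proof}
Let $\zeta=\xi/|\xi|$ with $\xi\in\Xi$. The description of the jumps of the slices, the area formula and \eqref{eq:GBD} give
\[
\int_{J_u^M}\min\{1,|[u]\cdot\zeta|\}\,|\nu_u\cdot\zeta|\dd\Hn\le\hat\mu_u(J_u^M).
\]
We have $\|[u]\odot\nu_u\|\ge c|[u]|$. At each point of $J_u^M$, one of the directions $\zeta$ therefore satisfies $|[u]\cdot\zeta|\ge c$ and $|\nu_u\cdot\zeta|\ge c$. Summing over $\Xi$ proves the first bound.

Outside $J_u^M$, the jumps of almost every slice $u^\zeta_y$ are smaller than $M$. The second bound follows from \eqref{eq:GBD}. Finally, the sets $J_u^M$ decrease to the empty set and $\hat\mu_u$ is finite.
\end{proof}

\begin{theorem}[Truncation in $GBD$]\label{thm:GBD}
Let $\Omega$ be bounded and open with $\Hn(\partial\Omega)<\infty$, and let $u\in GBD(\Omega)$. Let $\tilde u$ be its extension by zero and $J^M=J^M_{\tilde u}$. For every $M\ge1$ there are $v_M\in BD(\Omega)$ and a set $\omega_M$ satisfying \eqref{intro:main}. Moreover,
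\[
\Per(\omega_M)+|\omega_M|^{(n-1)/n}\le C\,\Hn(J^M)\longrightarrow0\quad\text{as }M\to\infty .
\]
\end{theorem}
\begin{proof}
In each direction, almost every line meets $\partial\Omega$ in finitely many points. On almost every line, \eqref{eq:GBD} shows that the slice of $u$ has finitely many jumps of size at least one and finite variation otherwise. The slice of $\tilde u$ is thus in $BV(\R)$. Each boundary point adds at most one to the integrand in \eqref{eq:GBD}. Hence $\tilde u\in GBD(B)$ for any ball $B\supset\overline\Omega$, and
\[
\hat\mu_{\tilde u}(B)\le\hat\mu_u(\Omega)+\Hn(\partial\Omega).
\]
By Lemma~\ref{lem:GBD}, Theorem~\ref{thm:main} applies to $\tilde u$ on $\R^n$ with $\Gamma=J^M$ and $\varepsilon=1$. Restricting the resulting field to $\Omega$ gives all assertions.
\end{proof}

\subsection{Approximate gradient and Korn--Poincar\'e inequality}
\begin{corollary}
Let $\Omega$ be any bounded open set. Every $u\in GBD(\Omega)$ is approximately differentiable at almost every point.
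\end{corollary}
\begin{proof}
We may assume that $\Omega$ is a ball. By (B2), $v_M$ is approximately differentiable a.e. At almost every point of $\{u=v_M\}$ this set has density one, so $u$ is approximately differentiable there. It remains to note that $|\omega_M|\to0$.
\end{proof}

\begin{corollary}
For $u\in GBD(B_{2r})$ there are a rigid motion $a$ and a set $\omega$ such that
\begin{gather*}
\Per(\omega)+|\omega|^{(n-1)/n}\le C\,\Hn(J_u^1),\\
\|u-a\|_{L^{n/(n-1)}(B_r\setminus\omega)}+\sup_{t>0}\,t\,\big|\{x\in B_r\setminus\omega:|\nabla u-\nabla a|>t\}\big|\le C\hat\mu_u(B_{2r}\setminus J_u^1).
\end{gather*}
\end{corollary}
\begin{proof}
Take $\Gamma=J_u^1$, $\varepsilon=1$ and $d=r/2$. If \eqref{eq:d} fails, choose $\omega=B_r$ and $a=0$. Otherwise Theorem~\ref{thm:main} and Lemma~\ref{lem:GBD} give $\omega$ and $v\in BD(B_r)$ with $|Ev|(B_r)\le C\hat\mu_u(B_{2r}\setminus J_u^1)$. Apply (B1) and (B2) to $v$, and use that $u=v$ and $\nabla u=\nabla v$ a.e.\ in $B_r\setminus\omega$.
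\end{proof}

\subsection{The Cantor part}
A Cantor part for $GBD$ functions was constructed by Dal Maso and Donati~\cite{DD}. The control of the perimeter allows us to transfer the theorem of De Philippis and Rindler to it.

\begin{corollary}
Let $u\in GBD(\Omega)$. There is a unique finite measure $\gamma$ on $\Omega$ with values in the symmetric matrices such that
\begin{equation}\label{eq:cantor}
\zeta\cdot\gamma(A)\zeta=\int_{\zeta^\perp}D^cu^\zeta_y(A^\zeta_y)\dd y
\end{equation}
for all unit vectors $\zeta$ and Borel sets $A\subset\Omega$. Its polar ${\rm d}\gamma/{\rm d}|\gamma|$ has the form $a(x)\odot b(x)$ for $|\gamma|$-a.e.\ $x$.
\end{corollary}
\begin{proof}
Uniqueness follows by polarization. The total variation of the right side of \eqref{eq:cantor} is at most $\hat\mu_u$, so it suffices to treat a ball $\Omega$. By Theorem~\ref{thm:GBD}, choose $v_j\in BD(\Omega)$ and sets $\omega_j$ of finite volume with $u=v_j$ a.e.\ outside $\omega_j$ and $\sum_j\Per(\omega_j)<\infty$. Let $A_j$ be the set of points where $\omega_j$ has density zero. Put $D_j=(\Omega\cap A_j)\setminus\bigcup_{i<j}A_i$.

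Fix $\zeta$. We use the slicing theory of sets of finite perimeter \cite[Section 3.11]{AFP}. For a.e.\ $y$, the set $(A_j)^\zeta_y$ is the complement of finitely many compact intervals, and the integral in $y$ of the number of endpoints is at most $\Per(\omega_j)$. By the Borel--Cantelli lemma, almost every line lies in $A_j$ for all large $j$.

On the open set $(\Omega\cap A_j)^\zeta_y$, the slices of $u$ and $v_j$ agree a.e., so their Cantor parts agree. Hence (B3) and \eqref{eq:GBD} give
\[
\sum_j|\zeta\cdot E^cv_j\,\zeta|(D_j)=\int_{\zeta^\perp}|D^cu^\zeta_y|(\Omega^\zeta_y)\dd y\le\hat\mu_u(\Omega).
\]
Taking $\zeta=\xi/|\xi|$, $\xi\in\Xi$, we see that $\gamma(A):=\sum_jE^cv_j(A\cap D_j)$ defines a finite measure. It satisfies \eqref{eq:cantor} by (B3). The sets $D_j$ are disjoint, so the form of the polar follows from (B4).
\end{proof}

\end{document}
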